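\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{asmp}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CX}{\mathcal X}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\str}{str}

\begin{document}

\title[Heavy sets and monodromy]{Heavy sets, Floer homology of symplectomorphisms and monodromy of degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
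We first prove a localization inequality for Floer homology. If a compact set $K$ is not heavy, then the rank of the Floer homology of any symplectomorphism is at most a constant times the volume of its graph over the complement of $K$.

We then use it to pass from Hodge theory to symplectic rigidity. Let $N$ be the logarithm of the monodromy of a projective degeneration whose smooth fiber $M$ is a Calabi-Yau manifold, an anticanonically polarized Fano manifold or a surface. If $N^\nu$ has different ranks on even and odd cohomology, then $M$ contains a $\nu$-parameter family of disjoint heavy coisotropic submanifolds. No condition is imposed on the singular fiber. As a consequence, the space of compactly supported functions on a $\nu$-ball embeds isometrically into $\Ham(M,\omega)$ for both the Hofer and the spectral norm, and the Entov-Polterovich function of some indecomposable idempotent is not a quasi-morphism.
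\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. A nonzero idempotent $e$ of the quantum cohomology $QH^*(M;\Lambda)$ determines spectral invariants $c(e;\cdot)$. Their homogenizations are
\[
\zeta_e(H)=\lim_{k\to\infty}\frac{c(e;kH)}{k},\qquad
\mu_e(\widetilde\psi)=\lim_{k\to\infty}\frac{c(e;\widetilde\psi^k)}{k},
\]
where $H\in C^\infty(M)$ and $\widetilde\psi\in\widetilde{\Ham}(M,\omega)$. Following Entov and Polterovich \cite{EP2}, a nonempty compact set $Y\subset M$ is called \emph{$e$-heavy} if $\zeta_e(H)\ge\min_YH$ for all $H$. It is called \emph{heavy} if it is $1$-heavy. Such sets are stably non-displaceable.

If $e$ is the unit of a field factor, then $\mu_e$ is a quasi-morphism and any two $e$-heavy sets intersect \cite{EP1,EP2}. Fukaya, Oh, Ohta and Ono \cite{FOOO} extended this theory to bulk deformations and gave a criterion for heaviness in terms of Lagrangian Floer theory. By computing potential functions on toric manifolds and on toric degenerations, they found continua of disjoint heavy tori. They also asked when $\mu_e$ remains a quasi-morphism for a toric factor which is not a field \cite[Problem 25.2]{FOOO}.

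It is natural to ask which feature of a general projective manifold produces families of disjoint heavy sets, and so prevents $\mu_e$ from being a quasi-morphism. The closely related problem of unboundedness of the spectral norm and of the boundary depth has been studied with the help of suitable Lagrangian submanifolds or of flows without nonconstant contractible orbits \cite{U,KS,Su}. Kawamoto \cite{K} related spectral invariants to degenerations with isolated hypersurface singularities through their vanishing spheres.

In this paper we give a criterion which involves only the action of the monodromy on cohomology. We work in the range where Floer theory is defined by classical transversality.

\begin{asmp}\label{semipos}
Throughout, $(M,\omega)$ is \emph{strongly semipositive}: no class $\beta\in\pi_2(M)$ satisfies $\omega(\beta)>0$ and $2-n\le c_1(\beta)<0$. This holds if $c_1=0$, if $M$ is monotone, or if $n\le2$.
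\end{asmp}

Our main tool is the next theorem. For a symplectomorphism $f$, not necessarily isotopic to the identity, let $HF(f)$ be its Floer homology over the Novikov field. Fix a Riemannian metric on $M$. For an open set $U$ let $\vol(f;U)$ be the $2n$-dimensional volume of $\{(x,f(x))\mid x\in U\}\subset M\times M$.

\begin{thm}\label{localization}
Let $K\subset M$ be a compact set which is not heavy. Then there is a constant $C$ such that
\[
\dim HF(f)\le C\,\vol(f;M\setminus K)\qquad\text{for all }f\in\Symp(M,\omega).
\]
\end{thm}

\begin{cor}
Let $K$ be a compact set which is not heavy, for example a displaceable one, and let $h\in\Symp(M,\omega)$. Then $\dim HF(hg)$, and hence the Lefschetz number of $hg$, is bounded as $g$ runs over all symplectomorphisms supported in $K$.
\end{cor}

Indeed, $hg=h$ on $M\setminus K$.

\begin{rem}
\begin{enumerate}
\item The case $K=\emptyset$ of Theorem \ref{localization} follows from the Crofton inequality of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}, which we also use. What is new is that $f$ may be arbitrarily complicated on $K$.
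\item The idea of the proof is as follows. Compose $f$ with the flow of a function $\chi$ which equals $1$ on $K$. The actions of the fixed points in $K$ increase with speed $1$. If the other fixed points are few compared with $\dim HF(f)$, then the \emph{average} of all the spectral values of $HF(f)$ increases with speed close to $1$. But $HF(f)$ is a module over quantum cohomology, so no spectral value can increase by more than $c(1;t\chi)$ in time $t$. The last step is the mechanism by which Kislev and Shelukhin \cite{KS} control barcodes by the spectral norm.
\end{enumerate}
\end{rem}

\begin{defn}\label{family}
An \emph{$e$-heavy family of rank $\nu$} is a proper submersion $\Psi:U\to B^\nu$ from an open subset of $M$ onto an open ball in $\R^\nu$, whose components Poisson commute and whose fibers are all connected and $e$-heavy.
\end{defn}

The fibers are then closed coisotropic submanifolds of codimension $\nu$.

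By a \emph{projective degeneration} we mean a closed analytic subset of $\Delta\times\C P^d$ which is smooth with connected fibers $X_t$ over the punctured disc $\Delta^*$. We take $M=X_t$, $t\ne0$, with the Fubini-Study form. Let $A$ be the monodromy on $H^*(M;\C)$. Some power $A^q$ is unipotent, and we put $N=q^{-1}\log A^q$ and
\begin{equation}\label{signedrank}
r_\nu=\sum_i(-1)^i\rank\big(N^\nu|_{H^i(M;\C)}\big).
\end{equation}

\begin{thm}\label{main}
Let $M$ be the smooth fiber of a projective degeneration with $r_\nu\ne0$ for some $\nu\ge1$. Then $M$ carries an $e$-heavy family of rank $\nu$, for some indecomposable idempotent $e$ of $QH^*(M;\Lambda)$.
\end{thm}

Let $\|\cdot\|$ be the Hofer norm on $\Ham(M,\omega)$. Let $\gamma$ be the spectral norm, so that $\gamma(\psi)$ is the infimum of $c(1;\widetilde\psi)+c(1;\widetilde\psi^{-1})$ over the lifts $\widetilde\psi$ of $\psi$.

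\begin{cor}\label{flats}
In the situation of Theorem $\ref{main}$ the following holds.
\begin{enumerate}
\item $\mu_e$ is not a quasi-morphism and $\zeta_e$ is not a quasi-state.
\item There is a group homomorphism $I:C_c^\infty(B^\nu)\to\Ham(M,\omega)$ such that
\[
\gamma(I(u))=\|I(u)\|=\max u-\min u .
\]
In particular $M$ has infinite spectral diameter.
\end{enumerate}
\end{cor}

\begin{rem}
\begin{enumerate}
\item If $N$ vanishes in all even degrees or in all odd degrees, the condition $r_\nu\neq0$ simply means $N^\nu\ne0$. This is the case for complete intersections, for surfaces with $b_1=0$, for threefolds with $h^{2,0}=0$, and for manifolds without odd cohomology. Thus Corollary \ref{flats} applies to every anticanonically polarized Fano threefold, and to every Calabi-Yau threefold with $h^{2,0}=0$, which has a degeneration with monodromy of infinite order.
\item Take the Hilbert schemes of $m$ points on the fibers of a type II degeneration of K3 surfaces. They have complex dimension $2m$, no odd cohomology, and $N^m\ne0$. So they carry a heavy family of rank $m$.
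\item When $\nu=n$ the fibers are Lagrangian tori. Compare the fibrations constructed by Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP}. The main interest of the theorem lies in the range $\nu<n$. There the fibers are not Lagrangian, and the criterion \cite[Theorem 1.6]{FOOO} does not apply to them. Our proof counts no holomorphic discs and needs no unobstructedness.
\item Read contrapositively, Corollary \ref{flats} is a partial converse to the Entov-Polterovich construction. If $\mu_e$ is a quasi-morphism for each indecomposable $e$, then $r_\nu=0$ for every degeneration of $M$ and every $\nu\ge1$.
\end{enumerate}
\end{rem}

\begin{rem}
We do not obtain a characterization of the manifolds of finite spectral diameter. The method says nothing about rigid varieties, or about families all of whose degenerations have finite monodromy. The signs in \eqref{signedrank} come from the Lefschetz number, and we do not know whether $N^\nu\ne0$ always suffices. Assumption \ref{semipos} is used only in Proposition \ref{floer}. We expect that proposition to hold in general by the virtual techniques of \cite{FOOO}, but we do not prove this here.
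\end{rem}

The paper consists of four parts. Part 1 recalls what we need about heavy sets and about Floer homology of symplectomorphisms. In Part 2 we prove Theorem \ref{localization} and deduce a purely symplectic criterion for the existence of heavy families, Theorem \ref{twist}. In Part 3 we verify this criterion for degenerations and prove Theorem \ref{main} and Corollary \ref{flats}. Part 4 is an appendix on circle actions near a normal crossing divisor.

\subsection{Notations and Conventions}

\begin{enumerate}
\item $\Lambda$ is the universal Novikov field over $\C$, with variable $T$, valuation $\mathfrak v_T$, valuation ring $\Lambda_0$ and maximal ideal $\Lambda_+$. It is algebraically closed.
\item The Hamiltonian vector field is defined by $\iota_{X_H}\omega=-dH$. Its flow is $\phi_H^t$.
\item We use the signs of \cite{EP2}, so that $c(1;H)=\max H$ for $C^2$-small autonomous $H$. See \cite[Subsection 1.3]{FOOO} for the comparison with the signs used there; the notion of heaviness is the same. We omit the customary constant factor in $\mu_e$.
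\item A map $M\to\R^m$ is \emph{involutive} if its components Poisson commute.
\item $\str$ is the supertrace on $H^*(M;\C)$. Circles are $\R/\Z$.
\end{enumerate}

\part{Review}

\section{Heavy sets: review}

We use the standard properties of spectral invariants \cite[Section 4]{FOOO}. The number $c(a;H)$ is monotone in $H$, and $c(a;H+s)=c(a;H)+s$ for constants $s$. We have $c(1;0)=0$ and
\[
c(ab;\widetilde\phi\widetilde\psi)\le c(a;\widetilde\phi)+c(b;\widetilde\psi),\qquad
c(a+b;H)\le\max\{c(a;H),c(b;H)\}.
\]
Consequently $\zeta_e$ is monotone, positively homogeneous and additive over constants. We write $1=\sum_je_j$ for the decomposition of the unit into indecomposable idempotents of $QH^{\rm even}(M;\Lambda)$.

\begin{lem}\label{heavy}
Let $Y\subset M$ be compact.
\begin{enumerate}
\item If $Y$ is not $e$-heavy, there is a smooth $\chi:M\to[0,1]$ with $\chi|_Y=1$ and $\zeta_e(\chi)<1$.
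\item If every neighborhood of $Y$ contains an $e$-heavy set, then $Y$ is $e$-heavy.
\item If $Y$ is heavy, then it is $e_j$-heavy for some $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $Y$ is empty take $\chi=0$. Otherwise choose $H$ and $s$ with $\zeta_e(H)<s<\min_YH$, and let $\chi$ be equal to $1$ on $Y$ and supported in $\{H>s\}$. For large $R$ we have $H\ge s-R+R\chi$. Hence $s>s-R+R\zeta_e(\chi)$.

(2) follows from the definition and the continuity of $H$.

(3) Otherwise take $\chi_j$ as in (1) for each $e_j$, and put $\chi=\prod_j\chi_j$. Then $\zeta_1(\chi)\le\max_j\zeta_{e_j}(\chi)<1=\min_Y\chi$.
\end{proof}

Mak, Sun and Varolgunes proved that the union of two Poisson commuting compact sets which are not heavy is not heavy. We need the following two cases.

\begin{thm}[{\cite[Corollary 1.8]{MSV}}]\label{union}
Let $Y_1,\dots,Y_l$ be compact sets which are either pairwise disjoint, or preimages of closed sets under one involutive map. If $Y_1\cup\dots\cup Y_l$ is heavy, then some $Y_i$ is heavy.
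\end{thm}

\section{Floer homology of symplectomorphisms: review}

Call $f\in\Symp(M,\omega)$ \emph{nondegenerate} if its graph is transversal to the diagonal. Its Floer complex $C(f)$ is the free $\Lambda_0$-module on $\Fix f$, graded modulo $2$ by the Lefschetz index. The differential counts rigid pseudoholomorphic sections of the product of $\R$ with the mapping torus of $f$, each with weight $T^{\text{energy}}$. We put
\[
HF(f)=H(C(f)\otimes\Lambda),\qquad L(f)=\operatorname{Im}\big(H(C(f))\to HF(f)\big).
\]
For this construction, its continuation maps and its pair-of-pants product, see \cite{DS}, \cite{S1} and \cite[Section 3]{S3}. Under Assumption \ref{semipos}, generic two-parameter families of almost complex structures have no spheres of negative Chern number, and bubbling is treated as in \cite{HS,S2}.

If $f$ and $f\phi_H^1$ are nondegenerate, continuation gives an isomorphism
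\[
\sigma_H:HF(f)\to HF(f\phi_H^1).
\]
These isomorphisms are compatible with concatenation and reversal of Hamiltonian paths. So $\dim HF(f)$ depends only on the coset of $f$ modulo $\Ham(M,\omega)$, and is thereby defined for all $f$. Taking Euler characteristics gives
\begin{equation}\label{lefschetz}
\dim HF(f)\ge|\str f^*|.
\end{equation}
We need two standard quantitative properties of $\sigma_H$.

\begin{prop}\label{floer}
Let $f$ be nondegenerate and $H\in C^\infty(M)$.
\begin{enumerate}
\item If $f\phi_H^1$ is nondegenerate and $b>c(1;H)$, then $\sigma_H(T^bL(f))\subset L(f\phi_H^1)$.
\item For small $t>0$, the map $\sigma_{tH}$ is induced by an isomorphism of complexes over $\Lambda$ under which $C(f\phi^t_H)$ corresponds to
\[
\bigoplus_{y\in\Fix f}\Lambda_0\,T^{a_y(t)}v_y(t),\qquad a_y(t)=tH(y)+o(t),
\]
for some basis $\{v_y(t)\}$ of $C(f)$.
\end{enumerate}
\end{prop}

\begin{proof}
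A solution $u$ of the continuation equation for a homotopy $H^\tau$ is counted with weight $T^{E(u)-\int\partial_\tau H^\tau(u)}$, where $E(u)\ge0$ is its geometric energy. In particular, continuation from $H'$ to $H$ lowers valuations by at most $\|H-H'\|_{C^0}$.

(1) Take a nondegenerate time-dependent $H'$ with $c(1;H')+\|H-H'\|_{C^0}<b$. The Hamiltonian fibration over the pair of pants with monodromies $f$, $\phi^1_{H'}$ and $f\phi^1_{H'}$ is flat. So the product
\[
C(f)\otimes C(\phi^1_{H'})\to C(f\phi^1_{H'})
\]
is defined over $\Lambda_0$; here we take $H'$ generic, so that the target is defined. The map $\sigma_{H'}$ is the product with the image $\mathbf 1_{H'}$ of the unit under the Piunikhin isomorphism. By the definition of the spectral invariant, $T^{b'}\mathbf 1_{H'}\in L(\phi^1_{H'})$ for $b'>c(1;H')$. Composing with the continuation from $H'$ to $H$ gives (1).

(2) For small $t$ the fixed points of $f\phi_H^t$ are nondegenerate and are continuations $y(t)$ of the points $y\in\Fix f$. Use regular continuation data which converge to translation invariant regular data as $t\to0$. By Gromov-Floer compactness and the implicit function theorem there is $\epsilon>0$ with the following property for small $t$. The only solutions with $E(u)<\epsilon$ are the deformations of the constant solutions, one for each $y$. Such a solution joins $y$ to $y(t)$ and has $E(u)=O(t^2)$. So its weight is $T^{-a_y(t)}$ with $a_y(t)=tH(y)+o(t)$. Every other weight has exponent at least $\epsilon-O(t)$. Hence the matrix of the chain map is $\operatorname{diag}(T^{-a_y(t)})\cdot P$ with $P\equiv{\rm id}\bmod\Lambda_+$. We put $v_y(t)=P^{-1}y$.
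\end{proof}

\part{Localization of Floer homology}

\section{Proof of Theorem \ref{localization}}

\subsection{Algebraic preliminary}

A \emph{lattice} in a finite dimensional $\Lambda$-vector space $V$ is a finitely generated $\Lambda_0$-submodule which spans $V$. It is free, because $\Lambda_0$ is a valuation ring. For lattices $L,L'$ choose $P\in GL(V)$ with $PL=L'$ and put
\[
[L:L']=\mathfrak v_T(\det P).
\]
Then $[L:L'']=[L:L']+[L':L'']$ and $[L:T^bL]=b\dim V$. Moreover $[L:L']\ge0$ if $L'\subset L$.

Let $W\subset V$ be a subspace. The image of $L$ in $V/W$ is a lattice, hence free. So $L\cap W$ is a direct summand of $L$ and is a lattice in $W$. Taking $P$ block triangular, we see that $[L:L']$ is the sum of the corresponding numbers in $W$ and in $V/W$. Thus $L$ induces a lattice $L_Q$ in any subquotient $Q$ of $V$, and
\begin{equation}\label{subquot}
0\le[L_Q:L'_Q]\le[L:L']\qquad\text{if }L'\subset L.
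\end{equation}
For example $L(f)$ is the lattice induced by $C(f)$.

\begin{lem}\label{index}
If $L=\bigoplus\Lambda_0v_i$ and $L'=\bigoplus\Lambda_0T^{b_i}v_i$, then $\big|[L_Q:L'_Q]\big|\le\sum|b_i|$.
\end{lem}

\begin{proof}
Put $L''=L\cap L'$. Then $[L_Q:L'_Q]=[L_Q:L''_Q]-[L'_Q:L''_Q]$ and $[L:L'']+[L':L'']=\sum|b_i|$. Apply \eqref{subquot}.
\end{proof}

\subsection{Variation of the Floer lattice}

\begin{prop}\label{variation}
Let $\chi:M\to[0,1]$ be smooth and equal to $1$ on $K$, and let $R>0$. Suppose that $f\phi_\chi^t$ is nondegenerate for $t=0$, for $t=R$ and for almost all $t\in[0,R]$. Then
\[
\big(R-c(1;R\chi)\big)\dim HF(f)\le\int_0^R\#\big(\Fix(f\phi_\chi^t)\setminus K\big)\,dt .
\]
\end{prop}

\begin{proof}
Put $r=\dim HF(f)$. For those $t$ at which $f_t=f\phi^t_\chi$ is nondegenerate, define
\[
L_t=\sigma_{t\chi}^{-1}L(f_t)\subset HF(f),\qquad D(t)=[L_0:L_t].
\]
Let $t<t'$. We apply Proposition \ref{floer} (1) to $(f_t,(t'-t)\chi)$ and to $(f_{t'},(t-t')\chi)$. Since $c(1;H)\le\max H$, we get $0\le D(t')-D(t)\le r(t'-t)$. So $D$ extends to a Lipschitz function on $[0,R]$. The same statement applied to $(f,R\chi)$ gives $T^bL_0\subset L_R$ for all $b>c(1;R\chi)$. Hence
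\begin{equation}\label{upper}
D(R)\le r\,c(1;R\chi).
\end{equation}

Now fix $t$ with $f_t$ nondegenerate, and let $s>0$ be small. We compare the lattice of Proposition \ref{floer} (2), for $f_t$ and $s\chi$, with $T^sC(f_t)$. By Lemma \ref{index},
\[
|D(t+s)-D(t)-rs|=\big|[T^sL_t:L_{t+s}]\big|\le s\sum_{y\in\Fix f_t}(1-\chi(y))+o(s).
\]
The fixed points in $K$ do not contribute to the sum. Therefore
\[
D'(t)\ge r-\#(\Fix f_t\setminus K)
\]
for almost all $t$. We integrate this inequality and use \eqref{upper}.
\end{proof}

\subsection{Wrap-up of the proof}

By Lemma \ref{heavy} (1) there are $\chi:M\to[0,1]$ with $\chi|_K=1$ and $R>0$ such that $c(1;R\chi)\le R-1$. Since $d\chi=0$ at the points of $K$, the flow $\phi_\chi^t$ preserves $M\setminus K$.

We average Proposition \ref{variation} over a finite dimensional family of perturbations, as in \cite[Lemma 5.3]{CGG}. Choose functions $u_1,\dots,u_p$ whose differentials span every cotangent space of $M$. Let $\psi_s$ be the time-one map of $\sum s_iu_i$, and let $B\subset\R^p$ be a small ball centered at $0$. Then
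\[
\Theta_t(s,z)=(\phi_\chi^t\psi_s(z),z)\in M\times M
\]
is a submersion on a neighborhood of $\overline B\times M$, for all $t\in[0,R]$.

Let $f\in\Symp(M,\omega)$. The map $\psi_sf\phi_\chi^t$ is nondegenerate exactly when $s$ is a regular value of the projection $\Theta_t^{-1}(\text{graph of }f)\to B$. By the theorems of Sard and Fubini, $\psi_sf$ satisfies the hypothesis of Proposition \ref{variation} for almost all $s$. So for almost all $s$,
\begin{equation}\label{pointwise}
\dim HF(f)\le\int_0^R\#\big(\Fix(\psi_sf\phi_\chi^t)\setminus K\big)\,dt .
\end{equation}

Let $P_t\subset B\times M$ be the preimage under $\Theta_t$ of the graph of $f|_{M\setminus K}$. It is a submanifold of dimension $p$. The map $x\mapsto(s,f\phi_\chi^t(x))$ identifies $\Fix(\psi_sf\phi^t_\chi)\setminus K$ with the fiber of $P_t\to B$ over $s$. By compactness, $\overline B\times M$ is covered by a bounded number of uniformly bi-Lipschitz charts in which $\Theta_t$ is a linear projection. Hence $\vol P_t\le C'\vol(f;M\setminus K)$, with $C'$ independent of $f$ and $t$. The projection $P_t\to B$ does not increase volume, so the area formula gives
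\[
\int_B\#\big(\Fix(\psi_sf\phi_\chi^t)\setminus K\big)\,ds\le C'\vol(f;M\setminus K).
\]
Integrating \eqref{pointwise} over $B$, we obtain Theorem \ref{localization} with $C=C'R/\vol B$. \qed

\section{Criterion for the existence of heavy families}

\subsection{Statement of the result}

\begin{defn}\label{locaut}
A symplectomorphism $g$ is \emph{locally autonomous} if there are an involutive map $F=(F_1,\dots,F_m):M\to\R^m$ and a number $\kappa$ with the following properties.
\begin{enumerate}
\item The open sets $\{F_i<\kappa\}$ cover $M$.
\item $g=\phi^1_{F_i}$ on $\{F_i<\kappa\}$.
\end{enumerate}
\end{defn}

\begin{thm}\label{twist}
Let $g$ be locally autonomous, $h\in\Symp(M,\omega)$ and $\nu\ge1$. Suppose that
\[
\limsup_{k\to\infty}\frac{\dim HF(hg^k)}{k^{\nu-1}}=\infty .
\]
Then $M$ carries an $e$-heavy family of rank $\nu$ for some indecomposable idempotent $e$.
\end{thm}

The proof moves the twisting of $g$ into a neighborhood of the tropical hypersurface defined by $\min_i(F_i+a_i)$. The strata of codimension $\nu$ of this hypersurface will be forced to meet the heavy fibers, for every small $a$.

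\subsection{Volume growth}

Fix $\eta>0$ such that $\min_iF_i\le\kappa-5\eta$ on $M$. Let $a\in(-\eta,\eta)^m$ and $0<\epsilon<\eta$. For $x\in M$ and $s\ge0$ put
\[
I_s(x)=\big\{i\ \big|\ F_i(x)+a_i\le\min_j(F_j(x)+a_j)+s\big\},
\]
and define the compact set
\[
K_{a,\epsilon}=\{x\in M\mid\#I_{3\epsilon}(x)\ge\nu+1\}.
\]
Let $\mathfrak m:\R^m\to\R$ be the convolution of the minimum of the coordinates with a smooth probability density supported in $(-\epsilon,\epsilon)^m$. Then $\sum_i\partial_i\mathfrak m=1$. We put
\[
G=\mathfrak m(F+a),\qquad g_{a,\epsilon}=g\circ\phi_G^{-1}.
\]

\begin{lem}\label{growth}
$\vol(hg_{a,\epsilon}^k;M\setminus K_{a,\epsilon})=O(k^{\nu-1})$ as $k\to\infty$.
\end{lem}

\begin{proof}
Let $x_0$ be a point of the closure of $M\setminus K_{a,\epsilon}$ and put $I=I_{2\epsilon}(x_0)$. Since $I\subset I_{3\epsilon}(x)$ for $x$ near $x_0$, we have $\#I\le\nu$. For $i\in I$,
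\[
F_i(x_0)\le\min_jF_j(x_0)+2\eta+2\epsilon<\kappa .
\]
Near $F(x_0)+a$ the function $\mathfrak m$ depends only on the coordinates indexed by $I$. So there is a neighborhood $O$ of $F(x_0)$ such that, on $F^{-1}(O)$, we have $F_i<\kappa$ for $i\in I$ and
\[
X_G=\sum_{i\in I}w_iX_{F_i},\qquad w_i=\partial_i\mathfrak m(F+a),\qquad\sum_{i\in I}w_i=1 .
\]
The set $F^{-1}(O)$ and the functions $w_i$ are invariant under the commuting flows of the $F_j$.

Fix $i_0\in I$. By Definition \ref{locaut} (2) the flows of $F_{i_0}-F_i$, $i\in I\setminus\{i_0\}$, are $1$-periodic on $F^{-1}(O)$. They define an action $\Phi$ of the torus of dimension $\#I-1\le\nu-1$. Since $g=\phi^1_{F_{i_0}}$ on $F^{-1}(O)$, we have
\[
g_{a,\epsilon}^k(x)=\Phi(kw(x),x),\qquad w=(w_i)_{i\in I\setminus\{i_0\}}.
\]
The torus is compact. So near $x_0$ the differential of $hg_{a,\epsilon}^k$ has the form $P_k+kQ_k$, where $P_k$ and $Q_k$ are bounded uniformly in $k$ and $\rank Q_k\le\nu-1$. All its minors are then $O(k^{\nu-1})$, and so is the volume density of the graph. The lemma follows by compactness.
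\end{proof}

\subsection{Proof of Theorem \ref{twist}}

The maps $hg^k$ and $hg_{a,\epsilon}^k$ agree modulo $\Ham(M,\omega)$. So Theorem \ref{localization} and Lemma \ref{growth} imply that $K_{a,\epsilon}$ is heavy for every $\epsilon$. By Lemma \ref{heavy} (2) the decreasing intersection
\[
\bigcap_{\epsilon}K_{a,\epsilon}=\{x\mid\#I_0(x)\ge\nu+1\}
\]
is heavy. It is contained in the union, over subsets $J\subset\{1,\dots,m\}$ with $\#J=\nu+1$, of the sets
\[
Y_{a,J}=\{x\mid F_i(x)+a_i=F_j(x)+a_j\text{ for all }i,j\in J\}.
\]
By Theorem \ref{union}, for each $a$ one of the sets $Y_{a,J}$ is heavy. For fixed $J$, the set of $a$ for which $Y_{a,J}$ is heavy is closed in $(-\eta,\eta)^m$, by Lemma \ref{heavy} (2). Finitely many such sets cover the cube. So one of them, say for $J=\{j_0,\dots,j_\nu\}$, has an interior point.

The map
\[
\Psi=(F_{j_1}-F_{j_0},\dots,F_{j_\nu}-F_{j_0}):M\to\R^\nu
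\]
is involutive, and $Y_{a,J}$ is its fiber over $(a_{j_0}-a_{j_l})_{l=1}^\nu$. Thus all fibers of $\Psi$ over some nonempty open set are heavy, and in particular nonempty. Regular values are open and dense, so this open set contains a ball $B_0$ of regular values.

The set $\Psi^{-1}(B_0)$ has finitely many components $U_\alpha$, each a fiber bundle over $B_0$ with compact connected fibers. By Theorem \ref{union} and Lemma \ref{heavy} (3), for each $b\in B_0$ there is a pair $(\alpha,j)$ such that $U_\alpha\cap\Psi^{-1}(b)$ is $e_j$-heavy. For a fixed pair this is again a closed condition on $b$. So one pair works on a smaller ball $B^\nu$. This completes the proof. \qed

\part{Applications}

\section{Heavy families from degenerations}

In this section we prove Theorem \ref{main}.

\subsection{Choice of the test symplectomorphism}

\begin{lem}\label{test}
If $r_\nu\ne0$, there is $h\in\Symp(M,\omega)$ with $\str(N^\nu h^*)\ne0$.
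\end{lem}

\begin{proof}
The degeneration gives a holomorphic map from $\Delta^*$ to the open subset of the Hilbert scheme of $\C P^d$ which parametrizes smooth subvarieties. Let $S$ be the smooth locus of the Zariski closure of its image. It is a connected smooth quasi-projective variety carrying a smooth projective family. The points of $\Delta^*$ which are not mapped to $S$ form a discrete set. So a suitable circle around the origin is mapped to $S$, and $A$ belongs to the monodromy group $\Gamma$ of this family.

Parallel transport for the Fubini-Study form realizes each element of $\Gamma$ by a symplectomorphism of $M$. By Deligne's theorem \cite[Th\'eor\`eme 4.2.6]{D}, the representation of $\Gamma$ on each $H^i(M;\C)$ is semisimple.

Let $W_\alpha$ be the distinct irreducible constituents. Let $n_\alpha$ be the multiplicity of $W_\alpha$ in even cohomology minus its multiplicity in odd cohomology. The linear span of $\Gamma$ is the algebra $\prod_\alpha\operatorname{End}W_\alpha$. On this algebra $\str=\sum n_\alpha\operatorname{tr}_{W_\alpha}$. It contains $N$, which is a polynomial in $A$. If $\str(N^\nu P)=0$ for all $P\in\Gamma$, then $N^\nu$ vanishes on each $W_\alpha$ with $n_\alpha\ne0$. In that case $r_\nu=\sum n_\alpha\rank(N^\nu|_{W_\alpha})=0$.
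\end{proof}

\subsection{A power of the monodromy is locally autonomous}

Models of the monodromy by translations along tori go back to Clemens and A'Campo. Symplectic models were constructed by McLean \cite{Mc2} and by Fern\'andez de Bobadilla and Pe{\l}ka \cite{FP}. We give a direct proof of the version we need.

\begin{prop}\label{model}
There is a locally autonomous $g\in\Symp(M,\omega)$ with $g^*=\exp(\pm qN)$ for some integer $q>0$.
\end{prop}

\begin{proof}
After shrinking $\Delta$ and resolving singularities over the origin, we obtain a complex manifold $\CX$ and a projective map $\pi:\CX\to\Delta$ with the same fibers over $\Delta^*$. Its central fiber $X_0=\sum_{i=1}^md_iD_i$ has simple normal crossings. Take the pull-back of the product K\"ahler form on $\Delta\times\C P^d$, and add small multiples of curvature forms of exceptional divisors. This gives a K\"ahler form on $\CX$ whose restriction to $X_t$ is cohomologous to $\omega$.

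Lemma \ref{actions} in the appendix provides a cohomologous symplectic form $\Omega$ which tames the complex structure. It also provides commuting Hamiltonian circle actions near the $D_i$, with generators $\xi_i$ and Hamiltonians $\rho_i\ge0$. Taming forms form a convex set, so $(X_t,\Omega)$ is symplectomorphic to $(M,\omega)$ by Moser's theorem. Let $\theta:\CX\setminus X_0\to\R/\Z$ be the argument of the function $\pi$, normalized to have period $1$.

\begin{sublem}\label{positive}
Near $D_i$ and off $X_0$ we have $d\theta(\xi_i)>0$, and $\theta$ has degree $d_i$ on each orbit of $\xi_i$.
\end{sublem}

\begin{proof}
Near a point of $D_i$ write $\pi=u\prod_lz_l^{d_l}$, where $u$ is a unit and $D_l=\{z_l=0\}$. The field $\xi_i$ vanishes on $D_i$ and is tangent to each $D_l$. So $\xi_i(u)=O(|z_i|)$, and $\xi_i(z_l)=O(|z_i||z_l|)$ for $l\ne i$. Its linearization normal to $D_i$ is a positive rotation for some Euclidean metric. So $\operatorname{Im}(\xi_i(z_i)/z_i)$ is bounded below by a positive constant. This proves the inequality. An orbit bounds a normal disc which meets $D_i$ once, positively, and misses the other components. This gives the degree.
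\end{proof}

Choose $\delta>0$ so small that the tubes $\{\rho_i\le\delta\}$ are compact, the sublemma holds on them, and the $\rho_i$ Poisson commute on their intersections. Take a smooth function $b:(0,\infty)\to[0,\infty)$ with $b'<0$ on $(0,\delta)$, $b=0$ on $[\delta,\infty)$ and $b(x)\to\infty$ as $x\to0$. On $\CX\setminus X_0$ put
\[
H_0=-\log|\pi|,\qquad H_1=\sum_ib(\rho_i),\qquad H_s=(1-s)H_0+sH_1 .
\]
Let $W$ be the preimage of a closed disc so small that $W\subset\bigcup_i\{\rho_i<\delta\}$. We claim that
\begin{equation}\label{transverse}
d\theta(X_{H_s})<0\qquad\text{on }W\setminus X_0,\quad 0\le s\le1 .
\end{equation}
For $s=1$ this follows from the sublemma, since $X_{H_1}=\sum b'(\rho_i)\xi_i$. For $s=0$ we use the identity
\[
(n+1)\,dH\wedge d\theta\wedge\Omega^n=d\theta(X_H)\,\Omega^{n+1}
\]
and the positivity of $\Omega^n$ on the complex fibers of $\pi$. The other cases follow by linearity.

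Take $R$ large. Then $Y_s=\{H_s=R\}\cap W$ is a compact subset of the interior of $W\setminus X_0$ for all $s$. By \eqref{transverse}, $\theta:Y_s\to\R/\Z$ is a smooth family of fiber bundles, whose fibers are symplectic and transversal to the characteristics of $Y_s$. Let $M_s$ be the fiber over $0$. Then $M_0=X_t$ for $t=e^{-R}$, and $Y_0$ is the mapping torus of the monodromy. Moser's theorem identifies $(M_1,\Omega)$ with $(M,\omega)$, and the return map of the characteristic flow on $M_1$ acts on cohomology as $A^{\pm1}$.

Let $\widetilde Y$ be the infinite cyclic cover of $Y_1$ on which $\theta$ is real valued. Let $\tau$ be the deck transformation which raises $\theta$ by $1$. Let $p:\widetilde Y\to M_1=\{\theta=0\}$ be the projection along the characteristics. Then $p^*(\Omega|_{M_1})=\Omega|_{\widetilde Y}$, and $g_0=p\circ\tau|_{M_1}$ is the return map.

Take a common multiple $q$ of the $d_i$ such that $A^q$ is unipotent. Fix $0<\kappa<\delta/2$ and a smooth nondecreasing function $\lambda$ with $\lambda(x)=x$ for $x\le\kappa$ and $\lambda$ constant for $x\ge2\kappa$. Put
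\[
F_i=\lambda(q\rho_i/d_i),
\]
extended by a constant outside the tube. These functions Poisson commute with each other and with $H_1$. Hence they are constant along the characteristics of $Y_1$, and their Hamiltonian vector fields are tangent to $Y_1$. The projection $p$ maps these fields to the Hamiltonian vector fields of the restrictions $F_i|_{M_1}$. In particular the restrictions Poisson commute.

At each point of $Y_1$ we have $b(\rho_i)\ge R/m$ for some $i$. So for large $R$ the sets $\{F_i<\kappa\}$ cover $M_1$. On $\{F_i<\kappa\}$ the flow of $F_i$ runs $q/d_i$ times around the orbits of $\xi_i$ in unit time. By the sublemma, the time-one map of its lift to $\widetilde Y$ is $\tau^q$. Therefore the time-one map of $F_i|_{M_1}$ is $p\circ\tau^q=g_0^q$ on $M_1\cap\{F_i<\kappa\}$. We take $g=g_0^q$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Take $h$ as in Lemma \ref{test} and $g$ as in Proposition \ref{model}. The Lefschetz number of $hg^k$ is
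\[
\str\big(\exp(\pm kqN)\,h^*\big)=\sum_{j\ge0}\frac{(\pm qk)^j}{j!}\str(N^jh^*).
\]
This is a polynomial in $k$ of degree at least $\nu$. By \eqref{lefschetz} the hypothesis of Theorem \ref{twist} is satisfied, and Theorem \ref{main} follows. \qed

\section{Spectral norm and quasi-morphisms}

In this section we prove Corollary \ref{flats}. Let $\Psi:U\to B^\nu$ be an $e$-heavy family with $e$ indecomposable. For $u\in C_c^\infty(B^\nu)$ let $H_u$ be $u\circ\Psi$ extended by zero. Heaviness of the fibers gives $\zeta_e(H_u)\ge\max u$, and monotonicity gives the opposite inequality. So
\begin{equation}\label{osc}
\zeta_e(H_u)+\zeta_e(-H_u)=\max u-\min u .
\end{equation}
Let $\widetilde\psi$ be the class of the path generated by $H_u$. The left hand side of \eqref{osc} equals $\mu_e(\widetilde\psi)+\mu_e(\widetilde\psi^{-1})$. It would vanish if $\zeta_e$ were a quasi-state. It would also vanish if $\mu_e$ were a quasi-morphism, since $\mu_e(\widetilde\psi^k)+\mu_e(\widetilde\psi^{-k})$ would then be bounded in $k$. This proves (1).

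We put $I(u)=\phi^1_{H_u}$. The functions $H_u$ Poisson commute, so $I$ is a homomorphism. Clearly $\gamma(I(u))\le\|I(u)\|\le\max u-\min u$. For the opposite inequality we must consider all lifts of $I(u)$.

\begin{lem}\label{loop}
$\mu_e(\ell)+\mu_e(\ell^{-1})\le0$ for every $\ell\in\pi_1(\Ham(M,\omega))$.
\end{lem}

\begin{proof}
There is an invertible element $S\in QH^{\rm even}(M;\Lambda)$, given by the Seidel representation \cite{S2}, such that $c(e;\ell^k)=-\mathfrak v_T(eS^k)$ for all $k\in\Z$. (See \cite[Theorem 30.1]{FOOO}.) The ring $eQH^{\rm even}(M;\Lambda)$ is local and $\Lambda$ is algebraically closed. So $eS=z(e+x)$ with $z\in\Lambda\setminus\{0\}$ and $x$ nilpotent. The elements $(e+x)^k$, $k\in\Z$, lie in the $\C$-span of $e$ and finitely many powers of $x$, so their valuations are bounded below. Hence $\mu_e(\ell^{\pm1})\le\mp\mathfrak v_T(z)$.
\end{proof}

By the triangle inequality, $\mu_e\le c(1;\cdot)$, and $\mu_e$ is subadditive on commuting elements. Any lift of $I(u)$ has the form $\widetilde\psi\ell$ with $\ell\in\pi_1(\Ham(M,\omega))$, and $\ell$ is central. Using \eqref{osc} and Lemma \ref{loop} we find
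\begin{align*}
\max u-\min u&\le\mu_e(\widetilde\psi\ell)+\mu_e(\ell^{-1})+\mu_e((\widetilde\psi\ell)^{-1})+\mu_e(\ell)\\
&\le c(1;\widetilde\psi\ell)+c(1;(\widetilde\psi\ell)^{-1}).
\end{align*}
Taking the infimum over $\ell$ proves (2). \qed

\part{Appendix}

\section{Commuting circle actions near a normal crossing divisor}

The following lemma is a variant of the regularizations of McLean \cite{Mc1} and of Tehrani, McLean and Zinger \cite{TMZ}. We include a proof because we need the new form to tame the original complex structure.

\begin{lem}\label{actions}
Let $(\CX,J,\Omega_0)$ be a K\"ahler manifold. Let $D_1,\dots,D_m$ be compact connected smooth hypersurfaces with simple normal crossings. Then there are a symplectic form $\Omega$, cohomologous to $\Omega_0$ and taming $J$, and circle actions on neighborhoods of the $D_i$, with the following properties.
\begin{enumerate}
\item In a suitable tubular neighborhood, the $i$-th action is the positive rotation of the normal bundle of $D_i$ for some Euclidean metric. It preserves every $D_l$.
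\item It is generated, with respect to $\Omega$, by a function $\rho_i\ge0$ which vanishes exactly on $D_i$.
\item $\{\rho_i,\rho_l\}=0$ near $D_i\cap D_l$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction on $j$ we construct an action $\mathfrak a_j$ as in (1), with generator $\xi_j$ and radius function $\varrho_j$, and a taming symplectic form $\Omega_j$ cohomologous to $\Omega_0$. Call an object \emph{$i$-invariant} if it is invariant under $\mathfrak a_i$ on some neighborhood of $D_i$. We require:
\begin{itemize}
\item for $i<j$, the action $\mathfrak a_i$ commutes with $\mathfrak a_j$ and preserves $\varrho_j$ near $D_i\cap D_j$;
\item $\Omega_j$ is $i$-invariant for all $i\le j$.
\end{itemize}

Suppose this is done up to $j-1$. For a tensor or a connection $P$ and $i<j$, let $\operatorname{av}_iP$ be its average under $\mathfrak a_i$. Put
\[
\mathcal A_iP=(1-\chi(\varrho_i))P+\chi(\varrho_i)\operatorname{av}_iP,
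\]
where $\chi$ is a cut-off function equal to $1$ near $0$. Then $\mathcal A_iP$ is $i$-invariant. If the support of $\chi$ is small, $\mathcal A_i$ preserves $l$-invariance for $l<i$, by the induction hypothesis. So $\mathcal A_{j-1}\cdots\mathcal A_1P$ is $i$-invariant for all $i<j$.

Let $\mathcal N$ be the normal bundle of $D_j$. We apply this procedure to three objects:
\begin{enumerate}
\item[(a)] a connection on $T\CX$ which preserves $TD_l$ along $D_l$ for every $l$;
\item[(b)] a Hermitian metric on $\mathcal N$, regarded as a Euclidean metric;
\item[(c)] a complex linear splitting $\mathcal N\to T\CX|_{D_j}$ which takes values in $TD_l$ over $D_j\cap D_l$ for every $l\ne j$.
\end{enumerate}
They exist by a partition of unity. The conditions involving the $D_l$ are affine and invariant, so they survive averaging. At a point of $D_i\cap D_j$ the action $\mathfrak a_i$ is trivial on $TD_i$, hence on the image of the splitting and on $\mathcal N$. So, by taking the cut-off functions with small support, we can make the changes in (b) and (c) arbitrarily $C^0$-small.

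Composing the new splitting with the exponential map of the new connection gives a tubular neighborhood of $D_j$. It identifies $D_l$ with $\mathcal N|_{D_j\cap D_l}$ near the zero section, and it is $\mathfrak a_i$-equivariant near $D_i\cap D_j$ for $i<j$. We let $\mathfrak a_j$ be the rotation and $\varrho_j$ the norm for the new metric.

Along $D_j$, the linearization of $\mathfrak a_j$ is as close as we like to the complex linear action defined by the original (b) and (c). The average of a taming form under a complex linear action is taming. So we may assume that $\operatorname{av}_j\Omega_{j-1}$ tames $J$ near $D_j$. Put
\[
\beta=\int_0^1\!\!\int_0^t\mathfrak a_j(s)^*(\iota_{\xi_j}\Omega_{j-1})\,ds\,dt .
\]
Then $d\beta=\operatorname{av}_j\Omega_{j-1}-\Omega_{j-1}$ and $|\beta|=O(\varrho_j)$. We define
\[
\Omega_j=\Omega_{j-1}+d(\chi(\varrho_j)\beta)
=(1-\chi)\Omega_{j-1}+\chi\operatorname{av}_j\Omega_{j-1}+\chi'(\varrho_j)\,d\varrho_j\wedge\beta .
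\]
We choose $\chi$ with small support and with $\sup|x\chi'(x)|$ small. This is possible by taking a slowly varying function of $\log x$. The last term is then small, so $\Omega_j$ tames $J$. It is $i$-invariant for all $i\le j$. This completes the induction, and we put $\Omega=\Omega_m$.

Near $D_i$ the form $\iota_{\xi_i}\Omega$ is closed and vanishes on $D_i$. So it equals $-d\rho_i$ for a function $\rho_i$ vanishing on $D_i$. By invariance, the planes rotated by $\mathfrak a_i$ are $\Omega$-orthogonal to $TD_i$. The form $\Omega$ is positive on these planes, because it induces the complex orientations of $\CX$ and $D_i$. Hence the normal Hessian of $\rho_i$ is positive definite, which gives (2). Finally, $\xi_i$ and $\xi_l$ commute near $D_i\cap D_l$. So $\{\rho_i,\rho_l\}$ is locally constant there, and it vanishes on $D_i\cap D_l$. This gives (3).
\end{proof}

\end{document}
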